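\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,algorithm,algorithmic}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{remark}{Remark}[section]

\title{Approximating hard capacitated $k$-median via convex envelopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In capacitated $k$-median, we must open $k$ facilities of a metric space and assign clients to them, within the facilities' capacities, at minimum total distance. Li obtained a constant factor using $(1+\epsilon)k$ facilities, but for non-uniform capacities his algorithm may open a facility twice. When no facility may be duplicated or overloaded, the known constant-factor algorithms need about $2k$ facilities. We adapt the interpolation argument behind Chandrasekaran and Wang's analysis of the principal partition sequence and prove two results for arbitrary hard capacities:
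\begin{enumerate}
\item There is a randomized $O(\log(1/\epsilon))$-approximation that opens at most $(1+\epsilon)k$ distinct facilities and respects every capacity. Its running time is polynomial, independently of $\epsilon$. This removes the duplication from Li's theorem. It also improves his factor $O(\epsilon^{-2}\log(1/\epsilon))$ exponentially, which is new even for uniform capacities.
\item A convex combination of two solutions that opens $k$ facilities on average can be rounded to at most $k$ facilities, losing a factor of $1+2/\sqrt3<2.16$. Hence the Lagrangean relaxation of the cardinality constraint has a constant gap, although the natural linear program does not.
\end{enumerate}
We do not obtain a constant-factor approximation with exactly $k$ facilities.
\end{abstract}

\section{Introduction}
An instance of \emph{capacitated $k$-median} consists of a set $F$ of facilities with positive integer capacities $u_i$, a set $C$ of $n$ clients, a rational metric $d$ on $F\cup C$, and an integer $k$. We treat $F$ and $C$ as disjoint and allow distinct points to be at distance zero. For $S\subseteq F$, let
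\[
\cost(S):=\min\Big\{\sum_{j\in C}d(j,\sigma(j)):\ \sigma:C\to S,\ |\sigma^{-1}(i)|\le u_i\ \ \forall i\in S\Big\}.
\]
We call $S$ \emph{feasible} if such an assignment exists. The goal is to compute $\OPT:=\min\{\cost(S):|S|\le k\}$, which we assume to be finite. Here $k$ is part of the input.

The best known polynomial-time factor is $O(\log k)$ \cite{ABMMW19}. The natural linear program has an unbounded integrality gap even if $(2-\epsilon)k$ facilities may be opened (see \cite{Li15}). A central question has therefore been how few extra facilities suffice for a constant factor. We review it in three settings (see Table \ref{tab}).

\vspace{2mm}
\noindent\textbf{Uniform capacities.} Suppose that all $u_i$ are equal. Local search gives a constant factor with $O(k)$ facilities \cite{KPR00}. Li \cite{Li15} passed the barrier of $2k$ with a stronger relaxation, and obtained a factor of $\exp(O(1/\epsilon^2))$ with $(1+\epsilon)k$ facilities.

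\vspace{2mm}
\noindent\textbf{Soft capacities.} Suppose that the capacities are arbitrary, but a facility may be opened several times, with each copy counting towards $k$. Li \cite{Li16} obtained a factor of $O(\epsilon^{-2}\log(1/\epsilon))$ with $(1+\epsilon)k$ copies in total and at most two copies of each facility. For uniform capacities, the copies can be removed at a constant loss \cite{Li15}.

\vspace{2mm}
\noindent\textbf{Hard capacities.} This is the problem defined above, with arbitrary capacities and no copies. Aardal, van den Berg, Gijswijt, and Li \cite{ABGL15} gave a $(7+\epsilon)$-approximation with about $2k$ facilities. The result of \cite{Li16} leaves open whether $(1+\epsilon)k$ facilities suffice for a constant factor. To our knowledge, no such algorithm was known even with $1.99k$ facilities.

\subsection{Our Results}
\begin{enumerate}
\item We answer this question affirmatively, with a factor of $O(\log(1/\epsilon))$ (Theorem \ref{thm:main}). Since $\epsilon$ may depend on the input, we get a trade-off over the whole range. For example, $k+k/\log^{10}k$ facilities give a factor of $O(\log\log k)$, and any $\epsilon<1/k$ recovers the factor $O(\log k)$ with $k$ facilities.
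\item We round convex combinations of two solutions at a loss of $1+2/\sqrt3$ and with no extra facility (Theorem \ref{thm:bipoint}). This reduces a true constant-factor approximation to a Lagrangean multiplier preserving approximation for capacitated facility location (Corollary \ref{cor}).
\end{enumerate}

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Capacities & Facilities opened & Factor & Reference\\ \hline
Uniform & $(1+\epsilon)k$ & $\exp(O(1/\epsilon^2))$ & \cite{Li15}\\
Uniform or soft & $(1+\epsilon)k$ & $O(\epsilon^{-2}\log(1/\epsilon))$ & \cite{Li16}\\
Hard & about $2k$ & $7+\epsilon$ & \cite{ABGL15}\\
Hard & $k$ & $O(\log k)$ & \cite{ABMMW19}\\ \hline
\textbf{Hard} & $(1+\epsilon)k$ & $O(\log(1/\epsilon))$ & Theorem \ref{thm:main}\\ \hline
\end{tabular}
\caption{Polynomial-time guarantees without capacity violation.}
\label{tab}
\end{table}

Our starting point is Chandrasekaran and Wang's analysis \cite{CW23} of the algorithm of Narayanan, Roy, and Patkar \cite{NRP96} for submodular $k$-partition. The principal partition sequence supplies the vertices of the lower convex envelope of cost against size. The optimum is at least a convex combination of two neighbouring vertices. The algorithm then moves part of the way from one vertex to the other, using the cheapest pieces of their difference.

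In that setting, submodularity makes the envelope computable and makes neighbouring vertices nested. We need a substitute for both properties. For the first, we split the metric into $O(\epsilon^2k)$ random trees and compute a two-dimensional envelope for each tree. For the second, we write the difference of two \emph{load vectors} as a shipment along a forest. Shipping along any part of the forest keeps each load between its two original values, so no facility is ever needed twice.

\vspace{2mm}
\noindent\textbf{Organization.} Section \ref{sec:alg} describes the algorithm and Section \ref{sec:analysis} analyzes it. Section \ref{sec:exact} treats rounding without extra facilities.

\subsection{Related work}
One can instead keep $k$ facilities and relax the capacities by a factor of $1+\epsilon$. Constant factors are then known for uniform \cite{BRU16} and arbitrary \cite{DL16} capacities. With no violation, a factor of $3+\epsilon$ is achievable in time exponential in $k$ \cite{CL19}. Capacitated facility location, which has opening costs in place of a cardinality bound, admits constant factors \cite{BGG12,ASS17}.

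Several of our ingredients are borrowed. Adamczyk et al.\ \cite{ABMMW19} attach the instance to an uncapacitated solution and then use a tree embedding and dynamic programming. Configuration constraints for parts of an instance are central to \cite{Li16,DL16}, and the structure of extreme points is exploited in \cite{ABGL15}. Our random forest is a truncation of the decomposition of \cite{CKR04,FRT04}. Its hubs form a density net, as in work on embeddings and spanners with slack \cite{ABC05,CDG06}. The search for a multiplier in Corollary \ref{cor} follows Jain and Vazirani \cite{JV01}. The main new steps are the two interpolation results, Lemma \ref{lem:interp} and Theorem \ref{thm:bipoint}.

\section{Convex envelope based algorithm}\label{sec:alg}
For a vector $v$ on a finite metric space whose entries sum to zero, let $\|v\|$ be the minimum cost of shipping the positive part of $v$ to its negative part. We use the following standard facts about the transportation problem.
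\begin{enumerate}[(T1)]
\item $\|\cdot\|$ is a seminorm. It does not increase under a map that does not increase distances.
\item An optimal shipment whose support is a forest can be computed in polynomial time.
\item On a rooted tree, $\|v\|$ is the sum over the edges of the edge length times the absolute value of the total of $v$ below the edge.
\item If $0\le y_i\le u_i$ for all $i\in F$ and $y(F)=n$, then $\cost(\{i:y_i>0\})\le\|\one_C-y\|$. This follows from integrality of flows.
\end{enumerate}

A \emph{hub forest} on a set $T$ of points is a family of disjoint rooted trees. Every node has a location in the metric space, and the length of an edge is the distance between the locations of its ends. Every $x\in T$ is a node located at $x$. The \emph{route} between two nodes of the same tree is their tree path. The route between nodes of different trees goes up to the first root, directly to the second root, and then down. Let $D(x,y)$ be the length of the route. We prove the next lemma in Section \ref{sec:forest}; there $H_t$ denotes the $t$th harmonic number.

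\begin{lemma}\label{lem:forest}
Let $T$ be a set of points at positive distances from one another, and let $s$ be an integer with $2\le s\le|T|$. In polynomial time one can sample a hub forest on $T$ that always has at most $|T|/s$ trees and satisfies
\[
\E[D(x,y)]\le(65+64H_{2s})\,d(x,y)\qquad\forall x,y\in T.
\]
\end{lemma}

Given a hub forest on $T$, attach each $v\in F\cup C$ as a new leaf, located at $v$, below a nearest point $\tau(v)\in T$. For a tree $g$, let $o_g$ be its root, let $F_g$ and $C_g$ be its facilities and clients, and let $\|\cdot\|_g$ be the seminorm of its tree metric.

A \emph{load vector} of $g$ is a vector $y\in\R^{F_g}$ with $0\le y_i\le u_i$ for all $i$. Define its \emph{size} and its \emph{export} by
\[
q(y):=|\{i:y_i>0\}|,\qquad e(y):=|C_g|-y(F_g).
\]
The export may be negative. Let $\hat y$ be $y$ extended by the entry $e(y)$ at $o_g$. The \emph{cost} of $y$ is $c_g(y):=\|\one_{C_g}-\hat y\|_g$.

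For every pair $(q,\ell)\in\{0,\dots,k\}\times\{0,\dots,n\}$, keep a cheapest integral load vector of size $q$ and total load $\ell$, if one exists. Let $\mathcal Y_g$ be the resulting list.

By (T3), this list can be computed in polynomial time by dynamic programming. The state of a subtree is its number of loaded facilities and its total load. Children are combined one at a time. The edge above a subtree with $n'$ clients and total load $\ell$ contributes its length times $|n'-\ell|$.

The following linear program has polynomial size. It replaces the cost of each tree by its lower convex envelope as a function of size and export, and it ships the exports between the roots.
\begin{equation}\label{lp}
\begin{aligned}
\min\quad&\sum_g\sum_{y\in\mathcal Y_g}c_g(y)\,x_{g,y}+\sum_{g\ne h}d(o_g,o_h)\,\phi_{gh}\\
\text{s.t.}\quad&\sum_{y\in\mathcal Y_g}x_{g,y}=1,\qquad
\sum_{y\in\mathcal Y_g}e(y)\,x_{g,y}=\sum_{h\neq g}(\phi_{gh}-\phi_{hg})\qquad\forall g,\\
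&\sum_g\sum_{y\in\mathcal Y_g}q(y)\,x_{g,y}\le k,\qquad x,\phi\ge0.
\end{aligned}
\end{equation}

Fix an optimal solution. Let $\bar q_g,\bar e_g,\bar c_g$ be the average size, export, and cost of tree $g$ under the weights $x_{g,y}$. We may assume that at most three weights of each tree are positive. To arrange this, minimize the average cost subject to the three equations that fix the total weight, $\bar q_g$, and $\bar e_g$, and take a basic optimum.

We also use the fact that uncapacitated $k$-median has a polynomial-time $\gamma$-approximation for an absolute constant $\gamma$ \cite{JV01}. Ignoring the capacities, it gives a set $T\subseteq F$ with
\begin{equation}\label{eq:T}
|T|\le k\qquad\text{and}\qquad\sum_{j\in C}d(j,T)\le\gamma\,\OPT.
\end{equation}
After deleting co-located duplicates, the points of $T$ are at positive distances from one another.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
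\STATE \textbf{Input:} an instance and $\epsilon\in(0,1/2]$.
\STATE Compute $T$ satisfying \eqref{eq:T}. Set $L:=\lceil6/\epsilon\rceil$ and $s:=\min\{4L^2,|T|\}$.
\STATE Sample a hub forest by Lemma \ref{lem:forest}, or use a single node if $|T|=1$. Attach $F\cup C$ and compute the lists $\mathcal Y_g$.
\IF{there is only one tree $g$}
\STATE Return the support of a cheapest $y\in\mathcal Y_g$ with $e(y)=0$.
\ENDIF
\STATE Solve \eqref{lp}, with at most three positive weights per tree.
\STATE In each tree $g$, combine these vectors into one load vector $y^g$ by at most two applications of Lemma \ref{lem:interp}.
\STATE Return the union $S$ of the supports of the vectors $y^g$.
\end{algorithmic}
\caption{Convex envelope based algorithm for capacitated $k$-median}
\label{alg}
\end{algorithm}

\section{Approximation factor analysis}\label{sec:analysis}
This section proves our main theorem.

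\begin{theorem}\label{thm:main}
For every $\epsilon\in(0,1/2]$, Algorithm \ref{alg} returns a feasible set $S\subseteq F$ with $|S|\le(1+\epsilon)k$ and
\[
\E[\cost(S)]=O(\log(1/\epsilon))\cdot\OPT.
\]
Its running time is bounded by a fixed polynomial in the input length.
\end{theorem}

We first compare the envelope with the optimum. Let $\sigma^*$ be an optimal assignment, and set
\[
Z:=\sum_{j\in C}D(j,\sigma^*(j)),\qquad \alpha:=65+64H_{2s}.
\]
Since $s=O(1/\epsilon^2)$, we have $\alpha=O(\log(1/\epsilon))$.

\begin{lemma}\label{lem:lower}
The program \eqref{lp} has a solution of value at most $Z$ in which $x$ is integral. Moreover, $\E[Z]\le(2\alpha+2)(1+\gamma)\OPT$.
\end{lemma}
\begin{proof}
Restrict the loads of $\sigma^*$ to $F_g$. The parts of the routes that lie in tree $g$ ship $\one_{C_g}$ to the extension of this load vector. Hence the cost of the vector is at most the total length of those parts. Give weight one to the member of $\mathcal Y_g$ with the same size and total load, which costs no more. Let $\phi_{gh}$ be the number of clients of $C_g$ that $\sigma^*$ assigns to $F_h$. All constraints hold, and the value is at most $Z$.

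For a client $j$ and a facility $i$, we have $d(i,T)\le d(i,j)+d(j,T)$. Therefore $d(\tau(j),\tau(i))\le2d(i,j)+2d(j,T)$. By Lemma \ref{lem:forest},
\[
\E[D(j,i)]\le d(j,T)+\alpha\,d(\tau(j),\tau(i))+d(i,T)\le(2\alpha+2)\big(d(j,i)+d(j,T)\big).
\]
Summing over $j$ with $i=\sigma^*(j)$ and using \eqref{eq:T} completes the proof.
\end{proof}

\subsection{Interpolating between two load vectors}
An ordinary average of two load vectors has the right export and cost, but its support is the union of the two supports. The next lemma keeps the size close to the average size.

\begin{lemma}\label{lem:interp}
Let $y^0,y^1$ be load vectors of a tree $g$, let $p\in[0,1]$, and let $L\ge1$ be an integer. In polynomial time one can find a load vector $y$ such that
\begin{enumerate}[(i)]
\item $e(y)=(1-p)e(y^0)+p\,e(y^1)$,
\item $c_g(y)\le3\big((1-p)c_g(y^0)+p\,c_g(y^1)\big)$, and
\item $q(y)\le(1+1/L)\big((1-p)q(y^0)+p\,q(y^1)\big)+4L$.
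\end{enumerate}
\end{lemma}

We will cut a forest into small pieces that rarely overlap.

\begin{claim}\label{claim:pieces}
Let $G$ be a forest with $m$ edges and no isolated nodes. Its edges can be partitioned in polynomial time into subtrees, called pieces, with at most $2L$ nodes each, so that
\[
\sum_v(\mu(v)-1)\le m/L,
\]
where $\mu(v)$ is the number of pieces containing $v$.
\end{claim}
\begin{proof}
Root the components. While some component has at least $L$ edges, choose a deepest node $v$ that has at least $L$ edges below it. A branch at $v$ consists of a child's subtree and the edge joining it to $v$, so it has at most $L$ edges. Collect branches at $v$ until they have at least $L$ edges in total, and remove their edges as one piece.

This piece has at most $2L-1$ edges, and it shares at most the node $v$ with the remaining edges. There are at most $m/L$ such removals. Each remaining component that has an edge forms one further piece.
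\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:interp}]
By symmetry, assume that $p\le1/2$. Write $a:=q(y^0)$ and $b:=q(y^1)$. The vectors $\hat y^0$ and $\hat y^1$ both sum to $|C_g|$. Take an optimal shipment for $\hat y^0-\hat y^1$ whose support is a forest $G$. By (T1), its cost is
\[
w:=\|\hat y^0-\hat y^1\|_g\le c_g(y^0)+c_g(y^1).
\]
The nodes of $G$ are the points at which the two vectors differ. There are at most $a+b+1$ of them, so $G$ has at most $a+b$ edges. Each node is either only a source or only a sink.

Cut $G$ into pieces by Claim \ref{claim:pieces}. For a piece $P$, let $w_P$ be the cost of its shipments and let $\Delta_P$ be the change in loads that they cause. Then $\sum_Pw_P=w$ and $\sum_P\Delta_P=\hat y^1-\hat y^0$.

Next we estimate how each piece changes the size. Let
\[
X:=\{i\in F_g:y^0_i>0=y^1_i\},\qquad Y:=\{i\in F_g:y^1_i>0=y^0_i\}.
\]
Then $|Y|-|X|=b-a$. Let $Y_P$ be the set of nodes of $Y$ in $P$. Let $X_P$ be the set of nodes of $X$ that lie in $P$ and in no other piece. Put $\kappa_P:=|Y_P|-|X_P|$. Claim \ref{claim:pieces} gives
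\begin{equation}\label{eq:kappa}
\sum_P\kappa_P=\sum_{v\in Y}\mu(v)-|\{v\in X:\mu(v)=1\}|
\le|Y|-|X|+\sum_v(\mu(v)-1)\le b-a+\frac{a+b}{L}.
\end{equation}

We now select the cheapest pieces that go a $p$ fraction of the way in both size and export. Compute an optimal vertex $t$ of
\[
\min\Big\{\sum_Pt_Pw_P:\ \ \sum_P(t_P-p)\kappa_P=0,\ \ \sum_P(t_P-p)\Delta_P(o_g)=0,\ \ 0\le t_P\le1\ \ \forall P\Big\}.
\]
The constant vector $p$ is feasible, so $\sum_Pt_Pw_P\le pw$. There are only two equations, so at most two coordinates of $t$ are fractional.

Define $\hat y:=\hat y^0+\sum_Pt_P\Delta_P$, and let $y$ be its restriction to $F_g$. All pieces change a given coordinate in the same direction. Hence $y_i$ lies between $y^0_i$ and $y^1_i$, and $y$ is a load vector. The entries of $\hat y$ sum to $|C_g|$, so its entry at $o_g$ is $e(y)$. The second equation now gives (i).

For (ii), we use (T1) and $1+p\le3(1-p)$:
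\[
c_g(y)\le c_g(y^0)+pw\le(1+p)c_g(y^0)+p\,c_g(y^1)\le3\big((1-p)c_g(y^0)+p\,c_g(y^1)\big).
\]

For (iii), a facility enters the support only if it lies in $Y_P$ for some $P$ with $t_P>0$. If $t_P=1$, then every facility of $X_P$ leaves the support. The sets $X_P$ are disjoint, and $|X_P|+|Y_P|\le2L$ for every $P$. As at most two pieces are fractional,
\begin{align*}
q(y)&\le a+\sum_{P:t_P>0}|Y_P|-\sum_{P:t_P=1}|X_P|\ \le\ a+\sum_Pt_P\kappa_P+4L\\
&=a+p\sum_P\kappa_P+4L\ \le\ (1-p)a+pb+\frac{p(a+b)}{L}+4L\qquad\text{(by \eqref{eq:kappa})}.
\end{align*}
Finally, $p(a+b)\le(1-p)a+pb$ because $p\le1/2$.
\end{proof}

\begin{remark}
Some additive term in (iii) is necessary. If $y^0=0$ and $q(y^1)=1$, then for $p>0$ condition (i) forces $q(y)\ge1$, while the average size is only $p$. This is why we need few trees.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Mapping each node of a tree to its location does not increase distances. If there is only one tree, then Lemma \ref{lem:lower}, (T1), and (T4) show that the returned set satisfies $|S|\le k$ and $\cost(S)\le Z$.

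Suppose that there are at least two trees. Then $s<|T|$, so $s=4L^2$ and there are at most $k/(4L^2)$ trees. In a tree $g$, combine two of the vectors by Lemma \ref{lem:interp}, using their relative weights. Give the result their total weight and combine it with the third vector, if there is one. We obtain
\[
e(y^g)=\bar e_g,\qquad c_g(y^g)\le9\bar c_g,\qquad
q(y^g)\le(1+1/L)^2\bar q_g+(2+1/L)4L\le(1+3/L)\bar q_g+12L.
\]
Since $\sum_g\bar q_g\le k$, it follows that
\[
|S|\le\Big(1+\frac3L\Big)k+12L\cdot\frac{k}{4L^2}=\Big(1+\frac6L\Big)k\le(1+\epsilon)k.
\]

The sets $F_g$ partition $F$, so the vectors $y^g$ together form a vector $y$ with $0\le y_i\le u_i$ for all $i\in F$. The constraints of \eqref{lp} give $\sum_g\bar e_g=0$, and hence $y(F)=n$. Identifying each root with its location, we have
\[
\one_C-y=\sum_g(\one_{C_g}-\hat y^g)+\sum_g\bar e_g\one_{o_g},
\qquad
\sum_g\bar e_g\one_{o_g}=\sum_{g\ne h}\phi_{gh}(\one_{o_g}-\one_{o_h}).
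\]
By (T4), (T1), and Lemma \ref{lem:lower}, the set $S$ is feasible and
\[
\cost(S)\le\sum_gc_g(y^g)+\sum_{g\ne h}d(o_g,o_h)\phi_{gh}\le9Z.
\]
In both cases, $\E[\cost(S)]\le18(\alpha+1)(1+\gamma)\OPT$. Every step takes polynomial time, and $\epsilon$ enters only through the numbers $L$ and $s\le k$.
\end{proof}

\subsection{Sampling the hub forest}\label{sec:forest}
We stop the usual random decomposition at the scale where a point sees $s$ points of $T$. Only $O(s)$ centers can then separate a given pair.

\begin{proof}[Proof of Lemma \ref{lem:forest}]
For $x\in T$, let $\rho(x)$ be the smallest radius for which the closed ball around $x$ contains at least $s$ points of $T$. Then $|\rho(x)-\rho(y)|\le d(x,y)$ for all $x,y\in T$. Moreover, fewer than $s$ points are at distance less than $\rho(x)$ from $x$.

Scan $T$ in non-decreasing order of $\rho$. Make $x$ a \emph{hub} if its ball of radius $\rho(x)$ in $T$ is disjoint from the balls of the earlier hubs. There are at most $|T|/s$ hubs, and every $x$ has a hub within distance $2\rho(x)$. Create one root at each hub.

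\vspace{1mm}
\noindent\emph{Construction.} Choose $\beta$ uniformly from $[1,2)$ and, independently, a uniformly random order of $T$. Let $i_0$ be the largest integer for which $2^{i_0+1}$ is at most the minimum distance in $T$. For $i\ge i_0$, let $r_i:=\beta2^i$.

If $r_i<\rho(x)$, let the \emph{label} $\ell_i(x)$ be the first point in the order that is within distance $r_i$ of $x$. Otherwise, let $\ell_i(x):=\bot$. We have $\ell_{i_0}(x)=x$, because $s\ge2$. Let $h(x)$ be the largest $i$ with $\ell_i(x)\neq\bot$, so that $\rho(x)\le2r_{h(x)}$.

For $i_0\le i\le h(x)$, let $v_i(x)$ be the node named by the tuple $(i;\ell_i(x),\ell_{i+1}(x),\dots)$ and located at $\ell_i(x)$. Equal tuples name the same node. If $i<h(x)$, the parent of $v_i(x)$ is $v_{i+1}(x)$. If $i=h(x)$, its parent is the root at the hub nearest to $\ell_i(x)$, with ties broken in a fixed way. In both cases the tuple determines the parent. We identify $x$ with $v_{i_0}(x)$.

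The number of levels is polynomial in the input length. The forest depends on $\beta$ only through polynomially many comparisons with rational numbers, so it can be sampled in polynomial time.

\vspace{1mm}
\noindent\emph{Route lengths.} The path from $x$ to $v_i(x)$ has length at most $\sum_{j=i_0+1}^i(r_{j-1}+r_j)\le3r_i$. The edge from $v_{h(x)}(x)$ to its root has length at most $r_{h(x)}+2\rho(x)\le5r_{h(x)}$. Thus $x$ has depth at most $8r_{h(x)}$.

Fix $x\ne y$, and let $i^*$ be the highest level at which their labels differ. If their common label at level $i^*+1$ is not $\bot$, then they share a node at that level and $D(x,y)\le12r_{i^*}$. Otherwise $h(x),h(y)\le i^*$. Both depths are then at most $8r_{i^*}$, and the two roots are within distance $d(x,y)+16r_{i^*}$ of each other. In either case,
\begin{equation}\label{eq:route}
D(x,y)\le d(x,y)+32r_{i^*}\le d(x,y)+32\sum_ir_i\,\one[\ell_i(x)\ne\ell_i(y)].
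\end{equation}

\vspace{1mm}
\noindent\emph{Expectation.} The radius $r_i$ is uniform on $[2^i,2^{i+1})$. Hence, for all $0\le A\le B$,
\begin{equation}\label{eq:interval}
\E\Big[\sum_ir_i\,\one[A\le r_i<B]\Big]\le2(B-A).
\end{equation}
If exactly one of the two labels at level $i$ is $\bot$, then $r_i$ lies in the half-open interval between $\rho(x)$ and $\rho(y)$. By \eqref{eq:interval}, these levels contribute at most $2d(x,y)$ to the expected sum in \eqref{eq:route}.

Suppose instead that the labels differ and neither is $\bot$. For $z\in T$, let $A_z$ and $B_z$ be the smaller and the larger of $d(z,x)$ and $d(z,y)$. Let $z$ be the first point in the random order with $A_z\le r_i$. Since the labels differ, $A_z\le r_i<B_z$. Since neither label is $\bot$, the point $z$ belongs to
\[
W:=\{z'\in T:A_{z'}<\min\{\rho(x),\rho(y)\}\},
\]
and $|W|<2s$.

List $W$ as $z_1,z_2,\dots$ in non-decreasing order of $A_z$. Given $\beta$ with $A_{z_j}\le r_i$, the point $z_j$ is the first such point with probability at most $1/j$, as it must precede $z_1,\dots,z_{j-1}$. Also $B_{z_j}-A_{z_j}\le d(x,y)$. By \eqref{eq:interval}, these levels contribute at most $2H_{2s}\,d(x,y)$. Substituting both contributions into \eqref{eq:route} proves the lemma.
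\end{proof}

\section{Interpolation without extra facilities}\label{sec:exact}
Lemma \ref{lem:interp} uses extra facilities because it must match both size and export. When only the size matters, none are needed. The proof below follows the pattern of \cite{CW23}: take the cheapest pieces, and balance the resulting bound against the cost of an endpoint.

\begin{theorem}\label{thm:bipoint}
Let $S_1,S_2\subseteq F$ be feasible sets with $|S_1|\le k<|S_2|$, and define $a$ by $a|S_1|+(1-a)|S_2|=k$. In polynomial time one can find a feasible set $S$ with $|S|\le k$ and
\[
\cost(S)\le\Big(1+\frac2{\sqrt3}\Big)\big(a\,\cost(S_1)+(1-a)\,\cost(S_2)\big).
\]
\end{theorem}

The pieces come from the following lemma, in which $N(U)$ denotes the set of neighbours of $U$.

\begin{lemma}\label{lem:hall}
Let $G$ be a forest with bipartition $(X,Y)$. In polynomial time one can find at least $(|X|-|Y|)/2$ pairwise disjoint sets $U\subseteq X$ with $|N(U)|<|U|$.
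\end{lemma}
\begin{proof}
Root the components and process the nodes from the leaves upward. Each node may pass one subset of $X$, contained in its subtree, to its parent. We maintain two properties.
\begin{itemize}
\item A set $U$ passed by $x\in X$ has at most $|U|-1$ neighbours other than the parent of $x$.
\item A set $U$ passed by $y\in Y$ has at most $|U|$ neighbours, and $y$ is one of them.
\end{itemize}

At $y\in Y$, pair up the sets received from the children and output the union of each pair. The union of $U$ and $U'$ has at most $(|U|-1)+(|U'|-1)+1$ neighbours, as required. If one set is left over, pass it on.

At $x\in X$, suppose that every child passed a set, which holds vacuously at a leaf. Then pass on the union of these sets together with $x$. Otherwise, pass nothing. Both properties are preserved. If a root in $X$ passes a set, output that set too. The output sets are disjoint.

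For a node $v$, let $\delta(v)$ be the number of nodes of $X$ minus the number of nodes of $Y$ in its subtree. Let $m(v)$ be the number of pairs output in that subtree. Let $\iota(v)\in\{0,1\}$ indicate whether $v$ passes a set. We claim that
\[
\delta(x)\le2m(x)+\iota(x)\quad(x\in X),\qquad\delta(y)\le2m(y)+\iota(y)-1\quad(y\in Y).
\]
We use induction. At $y$, the number of sets received is twice the number of new pairs plus $\iota(y)$, which gives the second inequality. At $x$, the quantity $\delta(x)$ is at most $1+2m(x)$ minus the number of children that pass nothing, which gives the first. Summing over the roots shows that $|X|-|Y|$ is at most twice the number of output sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bipoint}]
Write $c_i:=\cost(S_i)$ and $B:=ac_1+(1-a)c_2$. If $a\ge1/2$, return $S_1$, whose cost is at most $2B$. So assume that $a<1/2$.

Let $y^1,y^2$ be the loads of optimal assignments to $S_1,S_2$. Take an optimal shipment for $y^2-y^1$ that is supported on a forest. Its cost is at most $c_1+c_2$. Let $G$ be the part of this forest between $X:=S_2\setminus S_1$ and $Y:=S_1\setminus S_2$, keeping all of $X\cup Y$ as nodes. For $U\subseteq X$, let $w(U)$ be the cost of all shipments that leave $U$, including those that end in $S_1\cap S_2$.

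Start from $y^2$ and perform the shipments leaving $U$. This empties $U$ and keeps every load between its values in $y^1$ and $y^2$. The new loads are supported on $(S_2\setminus U)\cup N(U)$. By (T1) and (T4), this set is feasible and costs at most $c_2+w(U)$.

Lemma \ref{lem:hall} gives $m\ge(|S_2|-|S_1|)/2$ disjoint sets. Let $t:=|S_2|-k=a(|S_2|-|S_1|)$, so that $t\le2am\le m$. Take $U$ to be the union of the $t$ sets with the smallest values of $w$. Then $|N(U)|\le|U|-t$, so we obtain a set of at most $k$ facilities. Its cost is at most
\[
c_2+\frac tm(c_1+c_2)\le2a\,c_1+(1+2a)c_2=:c'.
\]
Return the better of this set and $S_1$.

If $a\le1/4$, then $c'\le2B$. If $1/4<a<1/2$, let $\theta:=(1-a)/(1-2a+4a^2)$, which lies in $(0,1)$. Then
\[
\min\{c_1,c'\}\le(1-\theta)c_1+\theta c'=\frac{1+2a}{1-2a+4a^2}\,B.
\]
The last coefficient is largest at $2a=\sqrt3-1$, where it equals $1+2/\sqrt3$.
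\end{proof}

\begin{corollary}\label{cor}
\begin{enumerate}[(i)]
\item $\displaystyle\OPT\le\Big(1+\frac2{\sqrt3}\Big)\max_{\lambda\ge0}\ \min_{S\text{ feasible}}\big(\cost(S)+\lambda(|S|-k)\big)$.
\item Let $\Gamma\geq 1$ be a constant. Suppose that a polynomial-time algorithm returns, for every $\lambda>0$, a feasible set $S_\lambda$ with
\[
\cost(S_\lambda)+\lambda|S_\lambda|\le\Gamma\,\cost(S')+\lambda|S'|\qquad\text{for all feasible }S'.
\]
Then, for every fixed $\eta\in(0,1)$, capacitated $k$-median has a polynomial-time $(1+\eta)(1+2/\sqrt3)\Gamma$-approximation that opens at most $k$ facilities.
\end{enumerate}
\end{corollary}
\begin{proof}
By linear programming duality, the maximum in (i) is the least average cost of a distribution over feasible sets whose average size is at most $k$. A basic optimal distribution is either a single set of size at most $k$, or a pair of sets as in Theorem \ref{thm:bipoint}. This proves (i).

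For (ii), let $d_{\min}$ be the least positive distance; if there is none, the problem is trivial. Try the values $\lambda=(1+\eta)^j\eta\,d_{\min}/k$ for $j=0,1,\dots$, until $|S_\lambda|\le k$. The hypothesis gives
\begin{equation}\label{eq:lmp}
\cost(S_\lambda)+\lambda(|S_\lambda|-k)\le\Gamma\,\OPT.
\end{equation}
The search therefore stops once $\lambda>\Gamma\,\OPT$, which takes polynomially many steps.

If it stops at $j=0$, then $\cost(S_\lambda)\le\Gamma\,\OPT+\eta\,d_{\min}$. This suffices, since the cost of every solution is either zero or at least $d_{\min}$.

Otherwise, the last two sets are $S_2:=S_\lambda$ and $S_1:=S_{(1+\eta)\lambda}$, with $|S_1|\le k<|S_2|$. We have $a(k-|S_1|)=(1-a)(|S_2|-k)$. Averaging \eqref{eq:lmp} for the two sets, and then using \eqref{eq:lmp} once more for $S_2$, gives
\[
a\,\cost(S_1)+(1-a)\cost(S_2)\le\Gamma\,\OPT+\eta\lambda(|S_2|-k)\le(1+\eta)\Gamma\,\OPT.
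\]
Now apply Theorem \ref{thm:bipoint}.
\end{proof}

\section{Conclusion}
We showed that $(1+\epsilon)k$ facilities suffice for a constant-factor approximation under arbitrary hard capacities, and that the factor grows only logarithmically in $1/\epsilon$. This logarithm arises entirely from the random forest, since the interpolation loses only a factor of nine. A constant factor with exactly $k$ facilities remains open. By Corollary \ref{cor}, it would follow from an algorithm for capacitated facility location with uniform opening costs that loses a constant factor on the connection cost and nothing on the opening cost.

\end{document}
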